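# Harder–Narasimhan theory for the J-flow and the deformed Hermitian–Yang–Mills flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Atiyah–Bott theorem for the J-equation and the supercritical deformed Hermitian–Yang–Mills (dHYM) equation on any compact Kähler manifold, with no stability assumption. Along the natural flow, the distribution of the slope function converges to a Harder–Narasimhan measure defined by intersection numbers. This computes the infimum of every convex energy, including Donaldson's moment map energy and the Jacob–Yau volume. We construct the corresponding filtration. We also prove the Datar–Mete–Song conjecture on singular solutions of the unstable dHYM equation, on the supercritical branch, in all dimensions.

## 1. Introduction

### Setting

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $\beta=[\omega]$, $\alpha\in H^{1,1}(X,\mathbb R)$ and $dd^c=i\partial\bar\partial$. For a real $(1,1)$-form $\chi$ with eigenvalues $\lambda=(\lambda_j)$ relative to $\omega$, we treat two cases together.

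| Case | $\Gamma$ | $P(\chi)$ | $Q(\chi)$ | $f=P/Q$ |
|---|---|---|---|---|
| J | all $\lambda_j>0$ | $-n\chi^{n-1}\wedge\omega$ | $\chi^n$ | $-\operatorname{tr}_\chi\omega$ |
| dHYM | $\Theta:=\sum\operatorname{arccot}\lambda_j<\pi$ | $\operatorname{Re}(\chi+i\omega)^n$ | $\operatorname{Im}(\chi+i\omega)^n$ | $\cot\Theta$ |

Here $\operatorname{arccot}$ takes values in $(0,\pi)$. A form is *admissible* if $\lambda\in\Gamma$. Let $\mathcal A$ be the set of smooth admissible forms in $\alpha$. The equation is $f(\chi)=\text{const}$, and the flow
$$\dot\varphi=f(\chi_t),\qquad \chi_t=\chi_0+dd^c\varphi_t,\qquad \chi_0\in\mathcal A,\quad\varphi_0=0\tag{1.1}$$
is the J-flow, respectively the cotangent flow of [FYZ]. Put $R_c=P-cQ$. Let $\nu_\chi$ be the push-forward to $\mathbb R$ of the measure $Q(\chi)$ by the function $f(\chi)$.

Consider classes $L=\pi^*\alpha-[D]$, where $\pi:Y\to X$ is a modification from a compact Kähler manifold and $D$ is an effective $\mathbb R$-divisor. In case J, $L$ is a *test class* if it is big and nef. In case dHYM, $L$ is a test class if there is $b\in\mathbb R$ with
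$$(\operatorname{Re}-b\operatorname{Im})(L+i\pi^*\beta)^k\cdot\gamma^{m-k}\cdot Z\ge0\tag{1.2}$$
for all Kähler classes $\gamma$, all $m$-dimensional subvarieties $Z\subseteq Y$ and all $1\le k\le m$.

The numbers $P(L),Q(L)$ are computed using $\pi^*\beta$, and $Q(L)>0$ (see §5). Define
$$\tau=\sup_L\frac{P(L)}{Q(L)},\qquad G(c)=\sup_L\big(P(L)-cQ(L)\big)_+ .$$
These depend only on $(X,\alpha,\beta)$. In case J, $-\tau$ is the minimal slope $\zeta_{\min}$ of Datar–Mete–Song [DMS]. In case dHYM they call $L$ *semistable* if (1.2) holds with $b=P(L)/Q(L)$, and they define $\cot\theta_{\min}$ as the supremum of $P/Q$ over semistable classes.

### Previous results

Smooth solvability of both equations is governed by numerical stability [Ch, DP, So, CLT]. In the unstable case, [DMS, Conjectures 1.5 and 1.12] predict a unique singular solution with constant $\zeta_{\min}$, respectively $\cot\theta_{\min}$. They proved this on surfaces.

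They also predicted that this solution is the limit of the flow and of energy-minimizing sequences, and that an analogue of the Harder–Narasimhan filtration accounts for the remaining energy. They verified this picture in symmetric examples. The model is the Atiyah–Bott theorem for the Yang–Mills flow [AB, DW, Ja, Si].

The best general results so far are the following.

- Fu [Fu] proved that J-semistability is equivalent to $\zeta_{\min}=\mu$, where $\mu=n\alpha^{n-1}\beta/\alpha^n$.
- Murakami [Mu] obtained weak solutions and weak convergence of the flows in the boundary case of both equations. Fang–Ma [FM] proved partial regularity for the semistable J-equation.
- Liu [Liu] proved Conjecture 1.5, and convergence of the J-flow to its solution, smoothly off an analytic set.
- Lejmi–Székelyhidi [LS] bounded the J-energy from below using test configurations, and computed its infimum in symmetric examples. Xia [Xia] obtained sharp bounds for Calabi-type energies in terms of geodesic rays.

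Liu's theorem describes the flow away from an analytic set. In the unstable case a definite amount of volume concentrates on that set, and its slopes contribute to the limiting energy. We determine these slopes.

### Results

**Theorem A.** *Suppose $\mathcal A\neq\emptyset$. There is a compactly supported positive measure $\nu$ on $\mathbb R$ with $G(c)=\int(x-c)_+\,d\nu(x)$. For every initial form, $\nu_{\chi_t}\to\nu$ weakly along (1.1). For every convex $g:\mathbb R\to\mathbb R$,*
$$\inf_{\chi\in\mathcal A}\int_Xg(f(\chi))\,Q(\chi)=\lim_{t\to\infty}\int_Xg(f(\chi_t))\,Q(\chi_t)=\int g\,d\nu.\tag{1.3}$$

By Legendre duality, $\nu=G''$ is the distribution of slopes of the *Harder–Narasimhan curve*. This is the upper boundary of the closed convex hull of the origin and the points $(Q(L),P(L))$.

In case dHYM, take $g=\sqrt{1+x^2}$. Then (1.3) says that the infimum over $\mathcal A$ of the volume $\int_X|(\chi+i\omega)^n|$ of [JY] is the length of this curve. In case J, take $g=(x+\mu)^2$. This gives
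$$\inf_{\chi\in\mathcal A}\int_X(\operatorname{tr}_\chi\omega-\mu)^2\chi^n=2\int_0^\infty\Big[\sup_L\big(sL^n-nL^{n-1}\pi^*\beta\big)_+-(s-\mu)_+\alpha^n\Big]ds .$$
Fu's theorem corresponds to the case where $\nu$ is a point mass (Corollary 6.1).

A closed real $(1,1)$-current $T$ is *almost positive* if $T\ge-C\omega$. We write $f(T)\ge c$ if $T$ is almost positive and its absolutely continuous part $T_{ac}$ is admissible with $f(T_{ac})\ge c$ almost everywhere. Brackets denote non-pluripolar products [BEGZ], extended by multilinearity.

**Theorem B.** *Suppose a test class exists.*

1. *There is a unique current $T\in\alpha$ with $f(T)\ge\tau$. It satisfies $\langle P(T)\rangle=\tau\langle Q(T)\rangle$. It is the only almost positive solution of this equation in $\alpha$ with $T_{ac}$ admissible almost everywhere.*
2. *In case dHYM, $\tau=\cot\theta_{\min}$.*
3. *If $\mathcal A\ne\emptyset$, the flow converges weakly to $T$. So does every minimizing sequence in (1.3), for any smooth $g$ with $g''>0$.*
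4. *In case dHYM with $\mathcal A\neq\emptyset$, the flow converges to $T$ in $C^\infty_{loc}$ off a proper analytic subset.*

Parts 1 and 2 prove [DMS, Conjecture 1.12]. That conjecture does not specify a branch of the equation, and our uniqueness statement is on the supercritical one. In case J, part 1 and the convergence of the flow are due to Liu. To my knowledge, the remaining statements of Theorems A–C are new in this generality.

Fix a smooth form $\theta\in\alpha$.

**Theorem C.** *Suppose $\mathcal A\neq\emptyset$. For $c\le\tau$ let*
$$\psi_c=\sup\{u\le0: f(\theta+dd^cu)\ge c\},\qquad T_c=\theta+dd^c\psi_c,$$
*where $u$ is quasi-psh. Then $f(T_c)\ge c$, and $\psi_c$ is concave and nonincreasing in $c$. For all but countably many $c<\tau$,*
$$\int_X\langle Q(T_c)\rangle=\int_{x>c}d\nu,\qquad\int_X\langle P(T_c)\rangle=\int_{x>c}x\,d\nu .$$

Thus the singularity types of the $\psi_c$ form a filtration which realizes the Harder–Narasimhan curve.

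The proofs rest on a minimax principle (§4), which produces smooth almost-supersolutions and a singular subsolution at the same level. A regularization theorem (§3) turns subsolutions into test classes. It extends those of Demailly [De] and Liu to general concave constraints. Conversely, §5 turns test classes into subsolutions. In case J, that step is closely related to Fu's inequality and to Tosatti's transcendental Morse inequality [To].

## 2. Pointwise facts

Write $q=Q/\omega^n$, $f_j=\partial f/\partial\lambda_j$ and $K_b=\{\lambda\in\Gamma:f\ge b\}$. We use freely that a smooth symmetric concave function of the eigenvalues is a smooth concave function of the Hermitian matrix.

**Lemma 2.1.** *The set $\Gamma$ is open, convex and stable under increasing the $\lambda_j$. The functions $f$ and $\log q$ are concave, with positive partial derivatives. Each $K_b$ is closed in $\mathbb R^n$ and bounded below. On $K_b$ we have $q\ge q_b>0$, and $\nabla f$, $\nabla\log q$ are bounded.*

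*Proof.* Case J is elementary. In case dHYM, let $f^{(i)},q^{(i)}$ be the corresponding functions of the $n-1$ variables other than $\lambda_i$. In one variable, $\Gamma=\mathbb R$, $f=\lambda$ and $q=1$. Now $\lambda\in\Gamma$ exactly when the other variables are admissible and $\lambda_i+f^{(i)}>0$. Moreover
$$q=q^{(i)}\cdot(\lambda_i+f^{(i)}),\qquad f=\lambda_i-\frac{1+\lambda_i^2}{\lambda_i+f^{(i)}}.\tag{2.1}$$
On $x+y>0$, the function $(1+x^2)/(x+y)$ is convex and decreasing in $y$. So the convexity and concavity statements follow by induction. The rest follows from $\lambda_i>f$ and
$$f_i=\frac{1+f^2}{1+\lambda_i^2},\qquad\partial_i\log q=\frac{\lambda_i-f}{1+\lambda_i^2},\qquad q^2=\frac{\prod_j(1+\lambda_j^2)}{1+f^2}.\qquad\square$$

In case dHYM, diagonalizing $\chi$ also shows the following.

**(2.2)** If every sum of $k$ of the angles $\operatorname{arccot}\lambda_j$ is at most $\operatorname{arccot}b$, then $(\operatorname{Re}-b\operatorname{Im})(\chi+i\omega)^k$ is a strongly positive form.

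In particular, $\alpha$ is a test class when $\mathcal A\ne\emptyset$.

An *operator* is a function $H(x,\chi)=h(\xi(x),\lambda(\chi))$, where $\xi:X\to\mathbb R^r$ is smooth and:

- $h$ is smooth and concave on $\mathbb R^r\times\Gamma$, symmetric in $\lambda$, and $\partial h/\partial\lambda_j>0$;
- for bounded $\xi$, we have $h\le f+C$, and $\nabla h$ is bounded on each $K_b$.

Set $h=-\infty$ off $\Gamma$. We define $H(T)\ge c$ for currents as we did for $f$. By Lemma 2.1, both $f$ and $f+\rho-e^\sigma/q$ are operators, for any smooth functions $\rho,\sigma$.

**Lemma 2.2 (truncation).** *Given $c$, $\epsilon>0$ and a bound on $\xi$, there is $M$ such that $h(\xi,\lambda)\ge c$ implies $h(\xi,\min(\lambda,M))\ge c-\epsilon$. The minimum is taken coordinatewise.*

*Proof.* Suppose $(\xi_j,\lambda^j)$ is a counterexample for $M=j$. We may assume that $\xi_j$ converges and that $\lambda^j$ converges in $(-\infty,+\infty]^n$. Given $\eta>0$, for large $k$ and $j\gg k$ we have $|\xi_j-\xi_k|<\eta$ and $\min(\lambda^j,j)\ge\lambda^k-\eta$. The set $\{h\ge c-1\}$ is closed, and $\nabla h$ is bounded on it for bounded $\xi$. Hence $h(\xi_j,\lambda^k-\eta)\ge c-C\eta$ for small $\eta$, a contradiction. $\square$

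The truncated forms lie in a compact set of admissible forms. Uniform continuity and concavity therefore give the following.

**(2.3)** Let $H(T)\ge c$ and $\epsilon>0$. There are a bounded measurable form $A\le T$ and $\eta\in(0,1)$ such that, on every sufficiently small ball in a fixed finite atlas,
$$H(x,\bar A-3\eta\,\omega_x)\ge c-\epsilon .$$
Here $x$ is any point of the ball. The form $\bar A$ is any coefficientwise average of $A$ against an absolutely continuous probability measure on the ball.

## 3. Subsolutions and their regularization

**Lemma 3.1.** *On an open subset of $X$, let $\omega_j\to\omega$ locally uniformly, and let almost positive currents $T_j$ converge weakly to $T$. Take eigenvalues of $T_{j,ac}$ relative to $\omega_j$. Suppose their negative parts are locally uniformly integrable, and $(c-H(T_{j,ac}))_+\to0$ in measure. Then $H(T)\ge c$ there.*

*Proof.* Work on a relatively compact subset and fix $\epsilon>0$. Along a subsequence, the sets $E_j=\{H(T_{j,ac})<c-\epsilon\}$ have summable measures. Let $A_j$ be the truncation of $T_{j,ac}$ off $E_j$, and $0$ on $E_j$.

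The $A_j$ are uniformly bounded, and $T_j\ge A_j-e_j\omega$ with $e_j\to0$ in $L^1$. For large $j$ we have $H(A_j)\ge c-3\epsilon$ off $E_j$, now relative to $\omega$. A weak $L^2$ limit $A$ satisfies $T\ge A$. By Mazur's lemma and concavity, $H(A)\ge c-3\epsilon$ almost everywhere. Let $\epsilon\to0$. $\square$

Let $T_k=\theta+dd^cu_k$, $k=1,2$, be almost positive. For $p>0$ put $u=p^{-1}\log(e^{pu_1}+e^{pu_2})$ and $w_k=e^{p(u_k-u)}$. Then
$$\theta+dd^cu\ge w_1T_{1,ac}+w_2T_{2,ac}+p\,w_1w_2\,i\partial(u_1-u_2)\wedge\bar\partial(u_1-u_2).\tag{3.1}$$
This is an identity for smooth functions. It follows in general by local convolution and Fatou's lemma. Letting $p\to\infty$ and using Lemma 3.1, we see that the condition $f(\theta+dd^cu)\ge c$ is preserved by taking maxima.

**Proposition 3.2.** *Let $T=\theta+dd^cu$ satisfy $H(T)\ge c$, and let $\epsilon>0$. There are a current $S=\theta+dd^cv$ and a proper analytic set $V$ such that:*

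1. *$v$ is smooth off $V$, tends to $-\infty$ along $V$, and $v\ge u-C$;*
2. *$H(S)\ge c-\epsilon$;*
3. *on a Kähler modification that is an isomorphism over $X\setminus V$, we have $\pi^*S=\tilde S+[D]$ with $\tilde S$ smooth and $D$ effective.*

*The residual class $L=[\tilde S]$ is a test class, and $R_s(L)=\int_{X\setminus V}R_s(S)$ for all $s$. If $f(S)\ge b$, then $C_b^{-1}\le Q(L)\le C_b$, with $C_b$ independent of $S$.*

*Proof.* Take $A,\eta$ from (2.3), with $-M\omega\le A\le M\omega$ and $M\ge2$. Put $N=8M^2/\eta$. Choose finitely many small coordinate balls $B_i'\Subset B_i''\Subset B_i$, with the $B_i'$ covering $X$. Write $\theta+N\omega=dd^c\rho_i$ near $\bar B_i$, and put $\phi_i=u+\rho_i$.

Let $\mathcal B_i$ be the Bergman kernel, on the diagonal, of the holomorphic functions in $L^2(B_i,e^{-m\phi_i})$. Set
$$v_i=m^{-1}\log\mathcal B_i-\rho_i .$$
By Nadel's coherence theorem, these holomorphic functions generate the multiplier ideal $\mathcal I$ of the weight $e^{-mu}$. Let $V$ be its zero set. The Ohsawa–Takegoshi theorem gives $v_i\ge u-C$.

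*Step 1: the Hessian of $v_i$.* Fix $x\in B_i\setminus V$, and choose linear coordinates with $\omega_x=I$. Put $A'=A-\eta I$. If the balls are small enough, then $\|A'\|\le2M$ and $dd^c\phi_i\ge E:=NI+A'$ on $B_i$.

Let $g$ be the reproducing kernel at $x$, normalized to have norm one. A bar over a matrix will denote its average against $|g|^2e^{-m\phi_i}$. Let $\ell\neq0$ be a complex affine function vanishing at $x$. Since $\ell g$ vanishes at $x$, it is orthogonal to $g$. Completing $g$ and $\ell g/\|\ell g\|$ to an orthonormal basis gives
$$\partial_\zeta\partial_{\bar\zeta}\log\mathcal B_i(x)\ge|d\ell(\zeta)|^2/\|\ell g\|^2 .$$

For holomorphic $k$ in $L^2$ we have $(k,\bar\ell g)=(\ell k,g)=0$. So $\bar\ell g$ is the minimal solution of $\bar\partial w=g\,d\bar\ell$. Hörmander's estimate gives
$$\|\ell g\|^2=\|\bar\ell g\|^2\le m^{-1}\int|d\ell|^2_{E}\,|g|^2e^{-m\phi_i}.$$
(For measurable $E$, apply the estimate to decreasing convolutions of $\phi_i$ and use dominated convergence.) Optimizing over $\ell$ yields
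$$m^{-1}dd^c\log\mathcal B_i(x)\ge\big(\overline{E^{-1}}\big)^{-1}.$$

Now $E^{-1}\le N^{-1}-N^{-2}A'+8M^2N^{-3}$. Also $F^{-1}\ge2N-N^2F$ for every positive matrix $F$. Therefore
$$(\theta+dd^cv_i)(x)\ge\bar A-2\eta\,\omega_x.\tag{3.2}$$

*Step 2: overlaps.* Let $x\in\overline{B_i''}\cap\overline{B_j''}$. On a ball about $x$ of uniform radius, $\rho_j-\rho_i=2\operatorname{Re}k$ with $k$ holomorphic. Let $\varsigma$ be a cutoff in this ball, equal to $1$ on the ball of half the radius. With $g$ as above, solve $\bar\partial w=ge^{mk}\bar\partial\varsigma$ on $B_j$ with weight $m\phi_j+n\log|z-x|^2$.

Then $w(x)=0$, and $\varsigma ge^{mk}-w$ is holomorphic with norm bounded independently of $m$ and $x$. By symmetry, $|v_i-v_j|\le C_0/m$ on the overlap, off $V$.

*Step 3: gluing.* Choose smooth functions $\sigma_i\le0$, equal to $0$ on $B_i'$ and to $-1$ near $\partial B_i''$. Let $v(x)$ be the regularized maximum, with parameter $1/m$, of the values $v_i+(C_0+3)\sigma_i/m$ over those $i$ with $x\in B_i''$. By Step 2, $v$ is smooth off $V$. Its Hessian dominates a convex combination of the Hessians of these functions. For large $m$, (3.2) and (2.3) give assertion 2.

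Let $\pi$ principalize $\mathcal I$, with local generator $s$. Then $\pi^*\mathcal B_i/|s|^2$ is the squared norm of a nowhere vanishing holomorphic map into a Hilbert space. Hence $\pi^*v-m^{-1}\log|s|^2$ is smooth, which is assertion 3.

If $f(S)\geq b$, then in case J we have $\tilde S\ge|b|^{-1}\pi^*\omega$. In case dHYM, (2.2) extends to all of $Y$ by continuity. So $L$ is a test class, and $Q(L)\ge q_b\beta^n$. For $N'$ large in terms of $b$, the class $L+N'\pi^*\beta$ is nef, and it is the nef class $\pi^*(\alpha+N'\beta)$ minus an effective divisor. This bounds its intersection numbers with $\pi^*\beta$, and hence $Q(L)$. $\square$

**Corollary 3.3.** *If $T\in\alpha$ and $H(T)\ge c$, then $\max_XH(\chi)\ge c$ for every $\chi\in\mathcal A$.*

*Proof.* Take $\theta=\chi$. At a maximum point of $v$ we have $S\le\chi$. Let $\epsilon\to0$. $\square$

## 4. A minimax principle

**Lemma 4.1.** *Let $\Phi=H$ or $\Phi=-e^{-H}$, where $H$ is an operator. The flow $\dot\varphi=\Phi(\chi_0+dd^c\varphi)$, with $\chi_0\in\mathcal A$ and $\varphi_0=0$, exists for all time. Along it, $\min H$ is nondecreasing, $\max H$ is nonincreasing, and*
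$$\varphi_{t+s}-\varphi_t\le\max_X\varphi_s.\tag{4.1}$$

*Proof.* Let $\mathcal L$ be the linearization. We have $(\partial_t-\mathcal L)\dot\varphi=0$, which gives the monotonicity. So $\chi_t$ stays in a fixed $K_b$, and the first derivatives of $\Phi$ stay bounded.

Apply $\Delta_\omega$ to the equation. Use concavity, and commute derivatives using $d\chi_t=0$. This gives
$$(\partial_t-\mathcal L)\operatorname{tr}_\omega\chi_t\le C(1+|\chi_t|)\le C\operatorname{tr}_\omega\chi_t+C' .$$
So on finite time intervals the eigenvalues stay in a compact subset of $\Gamma$. The parabolic Evans–Krylov estimate (see [Chu]) and Schauder estimates continue the flow. Finally, (4.1) is the comparison principle. $\square$

**Proposition 4.2.** *Let $H$ be an operator and $\mathcal A\neq\emptyset$. There are $\Lambda\in\mathbb R$, forms $\chi_j\in\mathcal A$ and a current $T\in\alpha$ such that*
$$\max_XH(\chi_j)\to\Lambda,\qquad H(\chi_j)\to\Lambda\ \text{ a.e.},\qquad H(T)\ge\Lambda .$$

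*Proof.* Run the flow with $\Phi=-e^{-H}$. Then $m(t)=\max\dot\varphi_t$ decreases to a limit $m_\infty=-e^{-\Lambda}$. Since $H$ is concave and bounded below along the flow,
$$(\partial_t-\mathcal L)\ddot\varphi=\Phi''(\dot\chi,\dot\chi)\le-e^{H}\ddot\varphi^2\le-C^{-1}\ddot\varphi^2 .$$
Hence $\ddot\varphi\le C/t$. (Liu uses such an Aronson–Bénilan inequality for the J-flow.) With (4.1) this gives
$$s\,\dot\varphi_{t+s}\le\max\varphi_s+Cs^2/t .$$
Take the maximum over $X$ and let $t\to\infty$. We get $\max\varphi_s\ge s\,m_\infty$.

The $\varphi_s$ are uniformly quasi-psh, so their mean values are at least $s\,m_\infty-C$. Therefore
$$\frac1s\int_0^s\!\!\int_X\big(m(t)-\dot\varphi_t\big)\,\omega^n\,dt\longrightarrow0 .$$
The integrand is nonnegative, so $\dot\varphi_{t_j}\to m_\infty$ almost everywhere along some sequence $t_j\to\infty$. Take $\chi_j=\chi_{t_j}$, let $T$ be a weak limit point, and apply Lemma 3.1. $\square$

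## 5. From test classes to subsolutions

We use the following form of G. Chen's theorem [Ch, Proposition 5.2, with constant twisting term].

> Let $\omega',\kappa$ be Kähler forms on a compact manifold $Y$, let $L'$ be a real $(1,1)$-class, and let $b\in\mathbb R$. Suppose that for some $\epsilon>0$,
> $$(\operatorname{Re}-b\operatorname{Im})(L'+s[\kappa]+i[\omega'])^m\cdot Z\ge\epsilon\,[\omega']^m\cdot Z$$
> for all $s\ge0$ and all subvarieties $Z\subseteq Y$ of dimension $m\geq1$. Then $L'$ contains a smooth form with $\Theta\le\operatorname{arccot}b$ relative to $\omega'$.

Let $L$ be a test class on $Y$, let $\kappa$ be a Kähler form on $Y$, and put $\gamma=[\kappa]$. We claim there are $t_k,\delta_k\downarrow0$ such that
$$L_k=L+t_k\gamma\ \text{ contains a form admissible for }\ \omega_k=\pi^*\omega+\delta_k\kappa .$$
In case J this is clear. In case dHYM, (1.2) gives
$$(\operatorname{Re}-b\operatorname{Im})(L+s\gamma+i\pi^*\beta)^m\cdot Z\ge s^m\gamma^m\cdot Z .$$
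Replacing $\pi^*\beta$ by $[\omega_k]$ changes the left side by at most $C\delta_k(1+s)^{m-1}\gamma^m\cdot Z$. So Chen's theorem applies when $\delta_k\ll t_k^n$. In the limit it also gives $Q(L)\ge q_b\beta^n>0$.

An operator $H$ on $X$ defines one on $(Y,\omega_k)$, using $h$ and $\xi\circ\pi$. Let $\Lambda_k$ be a constant given by Proposition 4.2 for the class $L_k$.

**Lemma 5.1.** *If $\liminf\Lambda_k\ge c$, there is $T\in\alpha$ with $H(T)\ge c$.*

*Proof.* The subsolutions in $L_k$ are bounded below by $-C\omega_k$. So they subconverge to some $T'\in L$ with $T'\ge-C\pi^*\omega$. Put $T=\pi_*(T'+[D])$, and apply Lemma 3.1 where $\pi$ is an isomorphism. $\square$

**Proposition 5.2.** *Let $L$ be a test class. Let $H=f+\rho-e^\sigma/q$ with $0\le\rho\le1$, and put $a=\int_Xe^\sigma\omega^n$. The term $e^\sigma/q$ may be omitted, in which case $a=0$. If $b<(P(L)-a)/Q(L)-1$, there is $T\in\alpha$ with*
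$$H(T)\ge\frac{P(L)-a+q_b\int_X\rho\,\omega^n}{Q(L)} .$$

*Proof.* Let $\chi_j\in L_k$ be given by Proposition 4.2. Integrate $H(\chi_j)Q(\chi_j)$ over $Y$, computing everything relative to $\omega_k$. This gives
$$\Lambda_kQ(L_k)\ge P(L_k)-\int_Ye^\sigma\omega_k^n+\liminf_j\int_Y\rho\,Q(\chi_j).$$
Dropping the last term shows that $\Lambda_k>b+1$ for large $k$. Since $f\ge H-1$, at almost every point we have $\chi_j\in K_b$ for large $j$. By Fatou's lemma, the last term is at least $q_b\int\rho\,\omega_k^n$. Apply Lemma 5.1. $\square$

Take $H=f$ in Proposition 5.2. Combined with Lemma 3.1 and Proposition 3.2, this gives
$$\tau=\max\{c:\ f(T)\ge c\text{ for some }T\in\alpha\}.\tag{5.1}$$
This number is finite: in case J we have $f<0$, and in case dHYM $f(T)\ge c$ forces $T\ge c\,\omega$.

For $\chi\in\mathcal A$ put $I_\chi(c)=\int_X(f(\chi)-c)_+\,Q(\chi)$.

**Corollary 5.3.** *Let $\chi\in\mathcal A$, let $L$ be a test class, and let $b<(P(L)-I_\chi(c))/Q(L)-1$. Then*
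$$R_c(L)+q_b\int_X\min\{1,(c-f(\chi))_+\}\,\omega^n\le I_\chi(c).$$

*Proof.* Approximate $(f(\chi)-c)_+\,q(\chi)$ uniformly by $e^\sigma$, and $\min\{1,(c-f(\chi))_+\}$ uniformly by $\rho$. Then $\max H(\chi)\le c+o(1)$. Combine Proposition 5.2 with Corollary 3.3. $\square$

## 6. Proof of Theorem A

**Step 1: $\inf_{\chi\in\mathcal A}I_\chi(c)=G(c)$ for each $c$.**

Corollary 5.3 gives $I_\chi\ge G$. For the converse, let $a>G(c)$. Apply Proposition 4.2 to
$$H_a=f-\frac{a}{\beta^n\,q}.$$
If $\Lambda>c$, Proposition 3.2 gives $S$ with $H_a(S)\ge c$. This means $R_c(S)\ge a\,\omega^n/\beta^n$, so the residual class has $R_c(L)\ge a$. That contradicts $a>G(c)$.

Hence $\Lambda\le c$. So $(f(\chi_j)-c)_+\le a/(\beta^nq)+o(1)$ uniformly, and $I_{\chi_j}(c)\le a+o(1)$.

**Step 2: $\nu_{\chi_t}$ converges.**

Define closed $(n-1,n-1)$-forms $P',Q'$ by $\delta P=\delta\chi\wedge P'$ and $\delta Q=\delta\chi\wedge Q'$. Put $\Sigma=P'-fQ'$. Then $dd^cw\wedge\Sigma=(\mathcal Lw)\,Q$, where $\mathcal L$ is the linearization of $f$. In particular $\Sigma>0$.

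For smooth convex $g$ let $\mathcal E_g(\chi)=\int g(f)Q$. Under a variation $\delta\chi=dd^cw$,
$$\delta\mathcal E_g=\int dd^cw\wedge\big(g'P'+(g-fg')Q'\big)=-\int g''(f)\,df\wedge d^cw\wedge\Sigma.\tag{6.1}$$
Taking $w=f$ shows that $\mathcal E_g$ is nonincreasing along (1.1). The measures $\nu_{\chi_t}$ have fixed mass and are supported in a fixed interval. Differences of smooth convex functions are dense in the continuous functions on that interval. So $\nu_{\chi_t}$ converges to a measure $\nu$, and
$$\int g\,d\nu\le\mathcal E_g(\chi_0)\quad\text{for all convex }g.\tag{6.2}$$

**Step 3: $\nu$ does not depend on $\chi_0$.**

This step is inspired by the distance-decreasing argument of Calabi–Chen [CC]. Suppose $\dot w=\mathcal Lw$ along the flow. Then
$$\frac d{dt}\int w^2Q=\int(dd^cw^2-2\,dw\wedge d^cw)\wedge\Sigma+\int f\,dd^cw^2\wedge Q'=-2\int dw\wedge d^cw\wedge\Sigma,$$
because $\Sigma+fQ'=P'$ is closed. Hence
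$$\int_0^\infty\!\!\int_Xdw\wedge d^cw\wedge\Sigma\,dt\le\frac12\int_Xw_0^2\,Q(\chi_0).\tag{6.3}$$

Join two admissible initial potentials by a segment with parameter $s\in[0,1]$. Let $\chi^s_t=\theta+dd^c\varphi_t^s$ be the resulting flows. Both $w=f$ and $w=\partial_s\varphi^s_t$ solve $\dot w=\mathcal Lw$, and $f$ is uniformly bounded. By (6.1), (6.3) and Cauchy–Schwarz,
$$\int_0^\infty|\mathcal E_g(\chi^1_t)-\mathcal E_g(\chi^0_t)|\,dt\le\int_0^1\!\!\int_0^\infty|\partial_s\mathcal E_g(\chi^s_t)|\,dt\,ds<\infty .$$
Both energies converge as $t\to\infty$, so their limits agree.

Thus (6.2) holds for every $\chi_0\in\mathcal A$ with the same $\nu$. This proves (1.3). Taking $g=(x-c)_+$ and using Step 1 gives $G(c)=\int(x-c)_+d\nu$. $\square$

**Corollary 6.1.** *In case J, put $\mu_Z=m\,\alpha^{m-1}\beta\cdot Z/\alpha^m\cdot Z$, where $m=\dim Z\geq1$. Let $\mu_{\max}$ be the supremum of $\mu_Z$ over irreducible $Z\subseteq X$. The limiting distribution of $\operatorname{tr}_{\chi_t}\omega$ has barycenter $\mu$, and the convex hull of its support is $[\zeta_{\min},\mu_{\max}]$.*

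*Proof.* The barycenter is constant along the flow. We have $G(c)>0$ exactly when $c<\tau$, which gives the left endpoint.

If $s>\mu_{\max}$, Chen's theorem for the twisted J-equation [Ch] gives a Kähler form $\chi\in\alpha$ with $\operatorname{tr}_\chi\omega\le s$. The flow preserves this bound.

If $s<\mu_Z$ with $Z\ne X$, consider the test classes $L_t$ obtained by blowing up $Z$ in [Fu, §2.2]. The expansions given there read
$$R_{-s}(L_t)=R_{-s}(\alpha)+\tbinom nm(\mu_Z-s)(\alpha^m\cdot Z)\,t^{n-m}+O(t^{n-m+1}).$$
So $\int(x+s)_+d\nu>\int(x+s)\,d\nu$, and $\nu$ charges $\{x<-s\}$. For $Z=X$, use the barycenter. $\square$

## 7. The canonical current and the filtration

**Lemma 7.1.** *If $T\in\alpha$ and $f(T)\ge c$, then $0\le R_c(T_{ac})\le\langle R_c(T)\rangle$ and $\int_X\langle R_c(T)\rangle\le G(c)$.*

*Proof.* Write $T=\theta+dd^cu$. Take $v,V,L$ from Proposition 3.2, and set $c'=c-2\epsilon$. The current $S_k=\theta+dd^c\max(u,v-k)$ satisfies $f(S_k)\ge c-\epsilon$. Its potential differs from $v$ by a bounded function. Computing on $Y$ shows that the Bedford–Taylor measure $R_{c'}(S_k)$ on $X\setminus V$ has total mass $R_{c'}(L)$.

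By (2.3), small local convolutions of $S_k$ lie in $K_{c'}$. Bedford–Taylor convergence and Fatou's lemma give
$$R_{c'}(S_k)\ge R_{c'}(S_{k,ac})\ge0\quad\text{on }X\setminus V.$$
On the plurifine open set $\{u>v-k\}$, these measures agree with $\langle R_{c'}(T)\rangle$ and $R_{c'}(T_{ac})$. Letting $k\to\infty$ gives $\langle R_{c'}(T)\rangle\ge R_{c'}(T_{ac})\geq R_c(T_{ac})$, and
$$\int_X\langle R_{c'}(T)\rangle\le R_{c'}(L)\le G(c)+2\epsilon\,Q(L).$$
Since $Q(L)$ is bounded, we may let $\epsilon\to0$. $\square$

**Proof of Theorem B(1).** A current with $f(T)\ge\tau$ exists by (5.1). Since $G(\tau)=0$, Lemma 7.1 shows that every such current satisfies $\langle R_\tau(T)\rangle=0$, and $f(T_{ac})=\tau$ almost everywhere.

Given two such currents, (3.1) with $p=1$ produces a third. Since $f$ is concave and strictly increasing, the gradient term in (3.1) must vanish almost everywhere. As $u_1-u_2\in W^{1,1}$, it is constant.

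For the last assertion we use the identity $(\langle T^k\rangle\wedge\omega^{n-k})_{ac}=T_{ac}^k\wedge\omega^{n-k}$ for Kähler currents [Liu, §2]. It extends to almost positive currents by multilinearity. So any solution with $T_{ac}$ admissible has $f(T_{ac})=\tau$ almost everywhere, and the uniqueness just proved applies. $\square$

**Proof of Theorem B(3).** Let $\chi_j$ be a minimizing sequence. By Theorem A, this includes any sequence $\chi_{t_j}$ along the flow with $t_j\to\infty$. The measures $\nu_{\chi_j}$ and $\nu$ have the same mass and barycenter, so
$$\mathcal E_g(\chi_j)-\int g\,d\nu=\int g''(c)\big(I_{\chi_j}(c)-G(c)\big)dc .$$
The functions $I_{\chi_j}-G$ are nonnegative and uniformly Lipschitz. Hence $I_{\chi_j}(\tau)\to G(\tau)=0$.

Regularizing $T$ gives test classes with $P/Q\to\tau$ and $C^{-1}\le Q\le C$. Applying Corollary 5.3 to them, with one fixed $b$, yields
$$q_b\int_X\min\{1,(\tau-f(\chi_j))_+\}\,\omega^n\le I_{\chi_j}(\tau)\to0 .$$

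We check the remaining hypotheses of Lemma 3.1. On $\Gamma$, any two eigenvalues have positive sum. So $\operatorname{tr}_\omega\chi_j>0$, and the normalized potentials are precompact in $L^1$. In case dHYM it also follows that the square of a negative eigenvalue is at most $|P+iQ|/\omega^n$. This is bounded in $L^1$, because $\int|R_\tau(\chi_j)|=2I_{\chi_j}(\tau)-R_\tau(\alpha)$. So the negative parts are uniformly integrable.

By Lemma 3.1, every limit point satisfies $f\ge\tau$. By part 1, it equals $T$. $\square$

**Proof of Theorem C.** Stability under maxima, Choquet's lemma and Lemma 3.1 show that $\psi_c$ belongs to its own defining family. Monotonicity is clear, and concavity follows from that of $f$.

Restrict $c$ to a compact interval and take $N$ large. Total non-pluripolar masses do not decrease when potentials become less singular [DDL]. So the masses $\int\langle(T_c+N\omega)^k\rangle\wedge\omega^{n-k}$ are monotone in $c$. Let $c<\tau$ be a point where all of them are continuous and where $\nu$ has no atom.

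Regularize $T_c$ with loss $\epsilon$, obtaining $v_\epsilon$ and $L_\epsilon$. Then $\psi_c-C_\epsilon\le v_\epsilon\le\psi_{c-\epsilon}+C_\epsilon$. Hence, for all $s$,
$$\int_X\langle R_s(T_c)\rangle=\lim_{\epsilon\to0}R_s(L_\epsilon)\le G(s).\tag{7.1}$$

Let $0<a<G(c)$. Propositions 5.2 and 3.2, applied to $H_a$, give $S'=\theta+dd^cv'$ with $f(S')\ge c$ and $R_c(L')\ge a$. Since $v'\le\psi_c+C\le v_\epsilon+C_\epsilon'$, on a common modification $L_\epsilon-L'$ is the class of an effective divisor $D'$.

Put $b=c-\epsilon$. On $K_b$ the form $P'-bQ'=\Sigma+(f-b)Q'$ is positive. By continuity it is semipositive on $Y$ along the segment $\tilde S_r=(1-r)\tilde S'+r\tilde S_\epsilon$. Therefore
$$R_b(L_\epsilon)-R_b(L')=\int_0^1\!\!\int_{D'}(P'-bQ')(\tilde S_r)\,dr\ge0 .$$
Let $\epsilon\to0$ and then $a\to G(c)$. This shows that equality holds in (7.1) at $s=c$. So the left side of (7.1) is the tangent line to $G$ at $c$, which is the assertion. $\square$

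## 8. The minimal angle and partial regularity for dHYM

Throughout this section we are in case dHYM. Put $f_*=\min_if^{(i)}$. This function is symmetric and concave, and $f_*>f$.

**Lemma 8.1.** *There are $\delta\in(0,1/5)$ and a current $\underline S\in\alpha$, of the type produced by Proposition 3.2, with $f(\underline S)\ge\tau-1$ and $f_*(\underline S)\ge\tau+3\delta$.*

*Proof.* Let $c=\cot\vartheta\in[\tau,\tau+1]$ and $\vartheta_j=\operatorname{arccot}\lambda_j$. Then
$$\frac{R_c}{\omega^n}=-\frac{\sin(\Theta-\vartheta)}{\sin\vartheta\,\prod_j\sin\vartheta_j}.$$
If $f+1\le c$, then $\Theta-\vartheta$ lies in a fixed compact subset of $(0,\pi)$. If $f^{(i)}\le c$, then $\vartheta_i\le\Theta-\vartheta<\pi-\vartheta$, so $\sin(\Theta-\vartheta)\ge\sin\vartheta_i\sin\vartheta$. Thus there is a uniform $\epsilon_0>0$ such that, on $\Gamma$,
$$\min(f+1,f_*)\le c\quad\Longrightarrow\quad R_c\le-\epsilon_0\,\omega^n.\tag{8.1}$$

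Regularizing $T$ gives a test class $L$ with $R_{\tau+5\delta}(L)>-\epsilon_0\beta^n$, for some small $\delta$. Use the notation of §5. By (8.1), for large $k$, every admissible form in $L_k$ has a point where $\min(f+1,f_*)>\tau+5\delta$.

For large $p$, the operator
$$H=-p^{-1}\log\Big(e^{-p(f+1)}+\sum_ie^{-pf^{(i)}}\Big)$$
lies between $\min(f+1,f_*)-\delta$ and $\min(f+1,f_*)$. So $\Lambda_k\ge\tau+4\delta$. Apply Lemma 5.1, and then Proposition 3.2 with loss $\delta$. $\square$

**Proof of Theorem B(2).** Semistable classes are test classes, so $\cot\theta_{\min}\le\tau$.

Conversely, for $0<s<1$ let $S$ regularize $T$ with loss $s\delta$. The current $(1-s)S+s\underline S$ satisfies $f\ge\tau-2s$ and $f_*\ge\tau$. Its residual class $L$, on a common modification, is a test class. Its slope $b=P(L)/Q(L)$ therefore lies in $[\tau-2s,\tau]$.

For this $b$, (1.2) holds for $k<n$ by (2.2), and it is an equality for $k=n$. So $L$ is semistable. Let $s\to0$. $\square$

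**Proof of Theorem B(4).** We adapt the barrier method of Song–Weinkove [SW]. Along the flow $f$ is bounded. Fix $N\ge1+\sup|f|$ and put $W=\sum_k(\lambda_k+N)$. Each summand is at least $1$.

*Step 1: for a suitable constant $B$,*
$$(\partial_t-\mathcal L)(\log W+Bf^2)\le C_1.\tag{8.2}$$
Use normal coordinates for $\omega$ that diagonalize $\chi$. Apply the second derivative formula for functions of eigenvalues, together with $\chi_{i\bar k,k}=\chi_{k\bar k,i}$. Discarding some nonpositive terms gives $(\partial_t-\mathcal L)W\le CW-\sum_iE_i$. Here, for fixed $i$ and $a_k=\chi_{k\bar k,i}$,
$$E_i=f_i\sum_{k\ne i}\frac{\lambda_i+\lambda_k}{1+\lambda_k^2}|a_k|^2-\sum_{j,l}f_{jl}\,a_j\bar a_l .$$
For the first sum, note that
$$\frac{1+\lambda_k^2}{\lambda_i+\lambda_k}=\lambda_k-\cot(\vartheta_i+\vartheta_k)\le\lambda_k-f\le\lambda_k+N .$$
For the second, put $y_j=a_j/(1+\lambda_j^2)$ and $y=\sum y_j$, so that $\nabla_if=(1+f^2)y$. Then
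$$-\sum f_{jl}\,a_j\bar a_l=2(1+f^2)\Big(\sum\lambda_j|y_j|^2-f|y|^2\Big).$$
The same formula for the concave function $f^{(i)}$ gives $\sum_{j\ne i}\lambda_j|y_j|^2\ge f^{(i)}|y-y_i|^2$. Completing the square and using (2.1),
$$\sum\lambda_j|y_j|^2-f|y|^2\ge\frac{1+\lambda_i^2}{\lambda_i+N}\,\Big|y_i-\frac{1+\lambda_if}{1+\lambda_i^2}\,y\Big|^2 .$$
Now use $2|z-z'|^2\ge|z|^2-2|z'|^2$ and $(1+\lambda_if)^2\le(1+\lambda_i^2)(1+f^2)$. Together with Cauchy–Schwarz, these give
$$E_i\ge f_i\sum_k\frac{|a_k|^2}{\lambda_k+N}-\frac{2|\nabla_if|^2}{\lambda_i+N}\ge\frac{f_i|\nabla_iW|^2}{W}-CWf_i|\nabla_if|^2 .$$
Since $(\partial_t-\mathcal L)f^2=-2\sum f_i|\nabla_if|^2$, this proves (8.2).

*Step 2: the barrier.* Write $\underline S=\chi_0+dd^cv$, with singular set $V$. Let $\lambda_n$ be the largest eigenvalue of $\chi_t$, and let $d$ be the diagonal of $\underline S$ in the frame above. By the Schur–Horn theorem and concavity, $f(d)\ge\tau-1$ and $f_*(d)\ge\tau+3\delta$. So $f(d+Me_n)\ge\tau+2\delta$ for a uniform $M$. Concavity then gives, off $V$,
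$$(\partial_t-\mathcal L)(\varphi-v)=f+\sum f_i(d_i-\lambda_i)\ge\tau+2\delta-Mf_n.\tag{8.3}$$

By Proposition 4.2 and (5.1), some admissible form has $f\le\tau+\delta$. Comparison with it gives $\varphi_s\le(\tau+\delta)s+C$. Put
$$m(t)=\min_X(\varphi_t-v),\qquad\tilde m(t)=\min_{0\le s\le t}\big(m(s)+(\tau+\delta)(t-s)\big).$$
By (4.1), $m-C\le\tilde m\le m$. Also $\tilde m(t)-(\tau+\delta)t$ is nonincreasing.

Let $B'=2C_1/\delta$, and consider
$$U=\log W+Bf^2-B'(\varphi-v-\tilde m).$$
Its maximum on $X\times[0,t_1]$ is attained off $V$. If it is attained at a positive time, then (8.2) and (8.3) give $0\le C_1-B'(\delta-Mf_n)$ there. So $f_n\ge\delta/(2M)$, which bounds $W$ at that point. Since $\varphi-v-\tilde m\ge0$, we conclude that $U\le C$ for all time. Thus
$$W\le Ce^{B'w},\qquad w=\varphi-v-m(t)\ge0.\tag{8.4}$$

*Step 3: conclusion.* By (8.4), $\Delta_\omega e^{-B'w}\ge-C$ off $V$. This inequality extends across $V$, since the function is bounded. The maximum of $e^{-B'w}$ is $1$, so the mean value inequality gives
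$$1\le Cr^{-2n}\int_Xe^{-B'w}\omega^n+Cr^2\quad\text{for all small }r .$$
Hence $w\le C$ on a set of measure at least $C^{-1}$. On that set $\varphi_t\le m(t)+C$. Since $\int(\sup\varphi_t-\varphi_t)\,\omega^n\le C$, we get $\sup\varphi_t\le m(t)+C$. Therefore
$$v\le\varphi_t-m(t)\le C,\qquad W\le Ce^{-B'v}.$$
So the flow is uniformly parabolic on compact subsets of $X\setminus V$. Interior Evans–Krylov and Schauder estimates bound all derivatives of $\chi_t$ there. Together with Theorem B(3), this gives $\chi_t\to T$ in $C^\infty_{loc}(X\setminus V)$. $\square$
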